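\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{\textbf{H}\hspace{-3pt}}
\newcommand{\Hyp}[1]{\textbf{H}\ref{#1}}

\newcommand{\rset}{\mathbb{R}}
\newcommand{\PE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\gen}{\mathcal{L}}
\newcommand{\Rot}{\mathsf{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\bpsi}{\bar\psi_\kappa}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

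\title{Residual diffusivity and the semicircle law\\ for smooth steady planar flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A smooth, steady, incompressible random flow in the plane is constructed whose effective diffusivity converges to a positive limit as the molecular diffusivity tends to zero. The flow consists of jets running along the interfaces of critical percolation. All its streamlines are closed, so residual diffusivity occurs without Lagrangian chaos. The limit is computed exactly, with a polynomial rate. It is one point of the Dykhne--Ruzin semicircle law, which we establish for transition layers of fixed width, uniformly in the percolation parameter. We also give a general criterion: for a bounded, isotropic and mirror symmetric stream function with no stagnation near its zero level, the effective diffusivity is bounded above and below uniformly in the molecular diffusivity.
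\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $\psi:\rset^2\to\rset$ be a stationary ergodic random field which is bounded together with its first two derivatives, and let $v=(-\partial_2\psi,\partial_1\psi)$ be the incompressible velocity field with stream function $\psi$. A passive tracer with molecular diffusivity $\kappa>0$ follows the stochastic differential equation
\begin{equation}\label{eq:sde}
\rmd X_t=v(X_t)\,\rmd t+\sqrt{2\kappa}\,\rmd B_t\;,
\end{equation}
where $(B_t)_{t\ge0}$ is a planar Brownian motion independent of $\psi$. For almost every realization of $\psi$, it obeys a central limit theorem \cite{Osa83,FK97},
\begin{equation}\label{eq:clt}
t^{-1/2}X_t\ \underset{t\to+\infty}{\Longrightarrow}\ \mathcal N(0,2D_\kappa)\;.
\end{equation}
The deterministic matrix $D_\kappa$ is called the effective diffusivity. The flow has \emph{residual diffusivity} if $D_\kappa$ stays between two positive multiples of the identity as $\kappa\downarrow0$. The rate of transport at large scales is then set by the flow and not by the molecular noise, as the notion of an eddy diffusivity presupposes.

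The question of whether a smooth flow can behave in this way has its roots in the work of Taylor \cite{Tay21}. Simulations indicate that chaotic periodic flows do \cite{BCVV95,MK99}. Proofs exist when the velocity is randomly renewed in time \cite{FK02}, and when the flow is replaced by an expanding map \cite{CIN25}; the latter paper points out the lack of any rigorous example among periodic flows. To our knowledge, residual diffusivity has not been proved for any smooth steady flow on $\rset^d$, periodic or random. Steady planar flows seem unlikely candidates, since their trajectories are confined to the level lines of $\psi$. In the smooth cases analyzed so far, $D_\kappa$ either vanishes or degenerates, see Section~\ref{subsec:comparison}.

We show that such flows can nevertheless have residual diffusivity. Our first result is a criterion. If the law of $v$ has rotational and mirror symmetry, so that $D_\kappa$ is a scalar, and if $|\psi|+|\nabla\psi|$ is bounded below, then
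\begin{equation}\label{eq:intro1}
0<c\le D_\kappa\le(\kappa^2+\norm{\psi}_\infty^2)^{1/2}\qquad\text{for all }\kappa\in(0,1]\;.
\end{equation}
Our second result identifies the limit in an explicit model. Give the cells of a hexagonal tiling independent signs, and let $\psi$ be equal to the sign of the cell, except in a layer of fixed width across which it passes smoothly from $-1$ to $1$. The velocity is $\mathrm C^\infty$ and is a local function of the signs, and each of its trajectories is periodic or constant. When the two signs are equally likely, we prove that
\begin{equation}\label{eq:intro2}
\lim_{\kappa\downarrow0}D_\kappa=1\;.
\end{equation}
Our flows are random, and the conjecture for chaotic periodic flows is not addressed here.

Section~\ref{sec:method} describes the method and relates it to the literature. The assumptions and the precise forms of \eqref{eq:intro1} and \eqref{eq:intro2} are in Section~\ref{sec:results}, and their proofs in Section~\ref{sec:proofs}. The percolation estimate that we need is established in Section~\ref{sec:perco}. Two auxiliary results on homogenization are proved in the Appendix.

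\subsection*{Notation}

The Euclidean scalar product and norm are written $\ps{\cdot}{\cdot}$ and $|\cdot|$. The open disc of center $x$ and radius $r$ is $\mathrm B(x,r)$, and $\mathrm B_r=\mathrm B(0,r)$. The rotation by $\pi/2$ is denoted by $\Rot$. For functions $f,g$ on $\rset^2$, set
\[
\nabla^\perp f=\Rot\nabla f\;,\qquad \{f,g\}=\ps{\nabla^\perp f}{\nabla g}=\det(\nabla f,\nabla g)\;,
\]
so that $v=\nabla^\perp\psi$. The norm of $\mathrm L^2(O)$ is $\norm{\cdot}_O$. For a stationary field $F$, $\PE[F]$ stands for $\PE[F(0)]$. We always take $\kappa\in(0,1]$.

\section{Effective diffusivity through the Jacobian of harmonic coordinates}
\label{sec:method}

\subsection{Method}

This subsection is an outline; complete statements follow in Section~\ref{sec:results}. The generator of \eqref{eq:sde} is
\begin{equation}\label{eq:generator}
\gen u=\kappa\Delta u+\{\psi,u\}=\dive(a\nabla u)\;,\qquad a=\kappa\,\Id-\psi\,\Rot\;.
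\end{equation}
Adding to the coordinate $x_i$ the solution $g_i$ of the Poisson equation $\gen g_i=-v_i$ gives harmonic coordinates $U=(U_1,U_2)$. The asymptotic variance in \eqref{eq:clt} is their Dirichlet energy. We evaluate it without solving the Poisson equation.

The Jacobian $J=\{U_1,U_2\}$ is nonnegative and has mean one, so it can be used as a probability density. For a flow with rotational symmetry, it turns out that
\begin{equation}\label{eq:variance}
D_\kappa^2=\kappa^2+\PE[\psi^2J]-\PE[\psi J]^2\;.
\end{equation}
Mirror symmetry forces $\PE[\psi J]=0$. Hence $D_\kappa$ can tend to zero only if $J$ concentrates near the zero level of $\psi$.

Suppose that this level is regular. Its neighborhood is then a union of channels, which we cut into pieces of length $1/\kappa$. On such a piece, advection provides a Poincar\'e inequality for solutions of $\gen u=0$ whose constant does not depend on $\kappa$. It follows that the mass of $J$ near the zero level is $O(D_\kappa)$. So $D_\kappa$ cannot be small, which is \eqref{eq:intro1}.

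To get \eqref{eq:intro2}, we must show that the mass of $J$ in the channels tends to zero. The flux which enters a piece of channel through one of its sides is the increment of a conjugate function. It can be computed along any path that stays in the adjacent phase. A percolation interface makes many detours, so there are such paths which are much shorter than the piece. The piece is therefore almost insulated, and $U$ is almost constant on the jet that it contains.

\subsection{Comparison with earlier work on the limit of small diffusivity}
\label{subsec:comparison}

General accounts of convection-enhanced diffusion can be found in \cite{Isi92,MK99}. For periodic cellular flows such as $\psi=\sin x_1\sin x_2$, $D_\kappa$ is of order $\sqrt\kappa$ \cite{FP94,Hei03,Kor04,NPR05}. Periodic planar flows with open channels give $1/\kappa$ along the channels and $\kappa$ across them \cite{FP94}. For generic short-range random stream functions, the prediction is $D_\kappa\approx\kappa^{3/13}$ \cite{Isi92}; it is derived in \cite{FP97} from hypotheses on the level lines. The role of the percolating level in related cell problems is examined numerically in \cite{Odd26}. In the cellular and generic random cases the percolating level carries, or is approached by, saddle points of $\psi$. Our criterion excludes precisely this.

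The positive results quoted above rest on other mechanisms. In \cite{FK02} the velocity is an Ornstein--Uhlenbeck process in time, and \cite{CIN25} uses the Bernoulli structure of an expanding map. The anomalous diffusion of \cite{AV25} is produced by a velocity field with infinitely many active scales, which is only H\"older continuous.

The closest results concern sharp interfaces. The matrix $a$ is the conductivity of a medium with Hall coefficient $\psi$. When $\psi$ takes only the values $\pm1$, planar duality gives $D_\kappa=(1+\kappa^2)^{1/2}$ for a symmetric mixture \cite{Dyk71}, and a semicircle law for general isotropic mixtures \cite{Mil88,DR94}. The value in \eqref{eq:intro2} is thus Dykhne's. In that model, however, $v$ is a singular measure. Smoothing changes $a$ by an amount of order one on a set of positive density, while the ellipticity is only $\kappa$, and it can destroy the effect. For instance, Dykhne's formula holds for $\sign(\sin x_1\sin x_2)$, whereas $D_\kappa\to0$ for $\sin x_1\sin x_2$.

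Several of our tools are borrowed. The positivity of the Jacobian is due to Alessandrini and Nesi \cite{AN09}, and it was used to bound effective Hall coefficients in \cite{BMM08}. Test functions which depend on $\psi$ appear in the energy estimates of \cite{Hei03,NPR05}. The comparison of correctors under a local change of the coefficients is in the spirit of \cite{GO11}.

\section{Residual diffusivity of steady planar flows}
\label{sec:results}

The following condition is in force throughout.

\begin{assumption}\label{H:basic}
The field $\psi$ is stationary and ergodic under the translations of $\rset^2$. It is almost surely $\mathrm C^2$, and $|\psi|$, $|\nabla\psi|$ and the operator norm of $\nabla^2\psi$ are bounded by a constant $K$. Its law is invariant under the rotation by $2\pi/k$ for some integer $k\ge3$.
\end{assumption}

We recall some standard facts, see \cite[Chapter 7]{JKO94} and \cite[Chapter 11]{KLO12}. Under \Hyp{H:basic}, for $e\in\rset^2$ there is a random function $U_e\in\mathrm C^2(\rset^2)$, linear in $e$, with the following properties.
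\begin{enumerate}[(I)]
\item\label{f:corr} $\gen U_e=0$, the field $\nabla U_e$ is stationary and square integrable with mean $e$, and almost surely $r^{-4}\int_{\mathrm B_r}(U_e(x)-\ps{e}{x})^2\,\rmd x\to0$ as $r\to+\infty$.
\item\label{f:massive} If $g_\lambda$ is the bounded solution of $\lambda g_\lambda-\gen g_\lambda=\ps{v}{e}$, then $\PE[|e+\nabla g_\lambda-\nabla U_e|^2]\to0$ as $\lambda\downarrow0$.
\item\label{f:D} Define $A_\kappa e=\PE[a\nabla U_e]$. The matrix $D_\kappa$ of \eqref{eq:clt} is the symmetric part of $A_\kappa$, and $\ps{e}{D_\kappa e}=\kappa\,\PE[|\nabla U_e|^2]$.
\end{enumerate}
We also use the orthogonality of potential and solenoidal fields: if $f$ and $g$ have square integrable gradients which are stationary functions of $\psi$, then
\begin{equation}\label{eq:divcurl}
\PE[\{f,g\}]=\det(\PE[\nabla f],\PE[\nabla g])\;.
\end{equation}

Let $U_1,U_2$ correspond to the canonical basis. Set $U=(U_1,U_2)$, $|\nabla U|^2=|\nabla U_1|^2+|\nabla U_2|^2$ and $J=\{U_1,U_2\}$. The matrix $A_\kappa$ commutes with a rotation of order $k\ge3$. We may therefore regard $D_\kappa$ as a positive number and write
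\begin{equation}\label{eq:A}
A_\kappa=D_\kappa\,\Id-\bpsi\,\Rot\;,\qquad \kappa\,\PE[|\nabla U|^2]=2D_\kappa\;.
\end{equation}
The real number $\bpsi$ is the effective Hall coefficient. Formula \eqref{eq:variance} is contained in the next statement.

\begin{proposition}\label{prop:jacobian}
Assume \Hyp{H:basic}. Then $J\ge0$ almost surely, and
\[
\PE[J]=1\;,\qquad \PE[\psi J]=\bpsi\;,\qquad \kappa^2+\PE[\psi^2J]=D_\kappa^2+\bpsi^2\;.
\]
\end{proposition}
\begin{proof}
See Appendix~\ref{app:jacobian}.
\end{proof}

The criterion requires two further conditions. The first one expresses that the velocity field and its mirror image $x\mapsto Sv(Sx)$ have the same law.

\begin{assumption}\label{H:mirror}
For some orthogonal reflection $S$, the fields $-\psi\circ S$ and $\psi$ have the same law.
\end{assumption}

\begin{assumption}\label{H:regular}
There is $m>0$ such that, almost surely, $|\psi|+|\nabla\psi|\ge m$ on $\rset^2$.
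\end{assumption}

\begin{theorem}\label{thm:criterion}
Assume \Hyp{H:basic}, \Hyp{H:mirror} and \Hyp{H:regular}. There is $c>0$, depending only on $K$ and $m$, such that for all $\kappa\in(0,1]$,
\[
c\le D_\kappa\le(\kappa^2+\norm{\psi}_\infty^2)^{1/2}\;.
\]
\end{theorem}
\begin{proof}
See Section~\ref{subsec:proof-criterion}.
\end{proof}

No mixing is assumed, and \Hyp{H:regular} is stable under perturbations which are small in $\mathrm C^1$. Residual diffusivity is thus a robust property within the class defined by \Hyp{H:basic} and \Hyp{H:mirror}. The assumptions can be met by a fully isotropic flow.

\begin{lemma}\label{lem:example}
There is a $\mathrm C^\infty$ field which satisfies \Hyp{H:basic}, \Hyp{H:mirror} and \Hyp{H:regular}, and whose law is invariant under all isometries of $\rset^2$.
\end{lemma}
\begin{proof}
Run random sequential adsorption with exclusion distance $1$ until saturation \cite{Pen01}. The resulting point set is an isometry-equivariant factor of a space-time Poisson process. It is $1$-separated, and every point of the plane is within distance $1$ of it. Its Delaunay triangles thus have sides in $[1,2]$ and angles at least $\pi/6$. Put independent symmetric signs on the vertices and let $\psi_0$ be their piecewise affine interpolation, which is Lipschitz with a universal constant. Let $\psi$ be the convolution of $\psi_0$ with a smooth radial probability density supported in $\mathrm B_\varepsilon$. Only \Hyp{H:regular} needs to be checked.

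Let $\varepsilon$ be a small universal constant and suppose that $|\psi(x)|\le1/2$. Then $|\psi_0|\le3/4$ on $\mathrm B(x,\varepsilon)$. This disc is therefore far from the vertices compared with $\varepsilon$, and it meets at most one edge. If it meets an edge, the endpoints of that edge have opposite signs. If not, it lies in a triangle which has such an edge. In both cases, the derivative of $\psi_0$ in the direction of this edge is constant on the disc, of modulus at least $1$. Hence $|\nabla\psi(x)|\ge1$.
\end{proof}

We turn to the model for which the limit is computed. Tile the plane with regular hexagons of side $1$. Give them independent signs, $+$ with probability $p$ and $-$ with probability $1-p$. The edges which separate opposite signs form disjoint simple curves, called \emph{interfaces}. Round each corner of each interface inside the disc of radius $1/10$ around it, always with a copy of the same arc, symmetric about the bisector, so as to obtain simple $\mathrm C^\infty$ curves. Their union $\Gamma$ splits the plane into a positive and a negative region, which agree with the signs of the hexagons outside those discs.

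Since $\Gamma$ is built from a single local pattern, we can fix $\delta\in(0,1/10]$ such that, whatever the signs, the curvature of $\Gamma$ is at most $1/(2\delta)$ and its closed normal segments of half-length $\delta$ are disjoint. Fix also an odd nondecreasing $f\in\mathrm C^\infty(\rset)$ with $f=1$ on $[\delta/2,+\infty)$. Set
\begin{equation}\label{eq:model}
\psi(x)=\pm f(\dist(x,\Gamma))\;,
\end{equation}
with the sign of the region which contains $x$. Finally, translate the whole picture by an independent vector, uniform in the hexagon centered at the origin. We call the result the \emph{percolation flow} with parameter $p$.

This field is $\mathrm C^\infty$ with bounded derivatives. It satisfies \Hyp{H:basic} with $k=6$, and \Hyp{H:mirror} when $p=1/2$. For every $p$, at least one sign has no infinite cluster \cite{Kes82}. All interfaces are therefore closed, and every trajectory of $v$ is periodic or constant.

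\begin{theorem}\label{thm:semicircle}
Consider the percolation flow. There are $C<\infty$ and $\nu>0$ such that for all $p\in[0,1]$ and $\kappa\in(0,1]$,
\begin{equation}\label{eq:semicircle}
1-C\kappa^{\nu}\le D_\kappa^2+\bpsi^2\le1+\kappa^2\;.
\end{equation}
For $p=1/2$, we have $\bpsi=0$ and $|D_\kappa-1|\le C\kappa^\nu$.
\end{theorem}
\begin{proof}
See Section~\ref{subsec:proof-semicircle}.
\end{proof}

The limit depends neither on the width of the jets nor on their profile.

\begin{remark}
Every point of the upper unit semicircle is approached as $\kappa\downarrow0$. Indeed, $(\bpsi,D_\kappa)$ equals $(-1,\kappa)$ at $p=0$ and $(1,\kappa)$ at $p=1$, so it suffices to see that it is continuous in $p$. Couple all values of $p$ through uniform variables attached to the hexagons. Testing the difference of the two corrector equations with the difference of the correctors gives
\[
\kappa^2\,\PE[|\nabla U^{p'}-\nabla U^{p}|^2]\le\PE[(\psi^{p'}-\psi^{p})^2|\nabla U^p|^2]\;,
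\]
and the right-hand side tends to $0$ as $p'\to p$ by dominated convergence.
\end{remark}

\section{Proofs of Theorem~\ref{thm:criterion} and Theorem~\ref{thm:semicircle}}
\label{sec:proofs}

In this section, $A\lesssim B$ means $A\le CB$, where $C$ may depend on $K$, $m$, $\delta$, $h$, $f$ and the rounding arc. It never depends on $\kappa$, on $p$, on the length $\ell$ introduced below, or on the realization of $\psi$.

Both proofs use the same geometric setting. We say that $\psi$ \emph{has channels} with parameters $\delta\in(0,1]$ and $h>0$ if there is a countable family of $\mathrm C^2$ curves $\gamma$, each parametrized by arc length on $\rset$ or on a circle and equipped with a unit normal $n$, such that the following holds.
\begin{enumerate}[(C1)]
\item The curvatures are at most $1/(2\delta)$. The maps $(s,y)\mapsto\gamma(s)+y\,n(s)$, $|y|\le\delta$, are injective and have disjoint images, called the channels.
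\item In these coordinates $\psi(s,\cdot)$ is nondecreasing, with $\psi(s,-\delta)\le-h$ and $\psi(s,\delta)\ge h$. Outside the channels, $|\psi|\ge h$.
\end{enumerate}
The area element of a channel lies between $\frac12\rmd s\,\rmd y$ and $\frac32\rmd s\,\rmd y$. The percolation flow has channels with $h=1$ and $\psi(s,y)=f(y)$.

Given $\ell\ge1$, we cover the channels by \emph{pieces} $P=I\times[-\delta,\delta]$, each with a weight $\chi=\chi_P(s)\in[0,1]$. A closed curve of length at most $4\ell$ gives a single piece, with $I$ the whole circle and $\chi=1$. On any other curve, take equally spaced nodes with spacing in $[\ell,5\ell/4]$. To each node, attach its hat function $\chi$ and the support $I$ of $\chi$. Then
\begin{equation}\label{eq:pieces}
|I|\le4\ell\;,\qquad|\nabla\chi|\le2/\ell\;,\qquad\sum_P\chi_P=1\ \text{ on the channels}\;,
\end{equation}
and almost every point lies in at most two pieces. If $I$ is an arc, $\chi$ vanishes at its ends. For a function $u$ on $P$, we write
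\begin{equation}\label{eq:G}
G(s)=\int_{-\delta}^{\delta}|\nabla u|(s,y)\,\rmd y\;,\qquad\text{so that}\qquad\int_IG^2\,\rmd s\lesssim\norm{\nabla u}_P^2\;.
\end{equation}

Let $\varphi(t)=\max(h^2-t^2,0)^2$. The next lemma bounds the mass of a Jacobian on a piece.

\begin{lemma}\label{lem:piece}
Suppose that $\psi$ has channels and that $\gen u_1=\gen u_2=0$. Set $F=u_1\nabla u_2-u_2\nabla u_1$. For every piece $P$,
\[
\int_P\chi\,\varphi(\psi)\{u_1,u_2\}\lesssim\ell^{-1}\int_P|F|+\kappa\int_P\chi\,|\nabla\psi|\,|F|\;.
\]
\end{lemma}
\begin{proof}
The functions $\chi\varphi(\psi)$ and $\chi\varphi'(\psi)$ are Lipschitz and vanish on $\partial P$. An integration by parts gives
\[
2\int_P\chi\varphi(\psi)\{u_1,u_2\}=-\int_P\varphi(\psi)\ps{\nabla^\perp\chi}{F}-\int_P\chi\varphi'(\psi)\ps{\nabla^\perp\psi}{F}\;.
\]
By \eqref{eq:generator},
\[
\ps{\nabla^\perp\psi}{F}=u_1\{\psi,u_2\}-u_2\{\psi,u_1\}=-\kappa\dive F\;.
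\]
A second integration by parts turns the last term into $-\kappa\int_P\ps{\nabla(\chi\varphi'(\psi))}{F}$. We conclude with \eqref{eq:pieces} and $\kappa\le1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}
\label{subsec:proof-criterion}

\begin{lemma}\label{lem:channels}
Assume \Hyp{H:basic} and \Hyp{H:regular}. Then $\psi$ has channels with $\delta=\min\{1,m/(2K)\}$ and $h=m\delta/2$.
\end{lemma}
\begin{proof}
On $\Gamma=\{\psi=0\}$ we have $|\nabla\psi|\ge m$. The components of $\Gamma$ are thus closed or bi-infinite $\mathrm C^2$ curves with curvature at most $K/m$. Let $n=\nabla\psi/|\nabla\psi|$. For $x,x'\in\Gamma$, Taylor's formula gives $|\ps{n(x)}{x'-x}|\le K|x'-x|^2/(2m)$. Hence, for $|y|\le\delta$,
\[
|x+y\,n(x)-x'|^2\ge y^2+|x-x'|^2/2\;.
\]
So $x$ is the unique point of $\Gamma$ closest to $x+y\,n(x)$, which proves (C1).

In a channel, $\partial_y\psi\ge m-K\delta\ge m/2$, and the first part of (C2) follows. Finally, $|\nabla\psi|\ge m/2$ on $\{|\psi|\le h\}$. From a point where $|\psi|<h$, a gradient line therefore reaches $\Gamma$ after a length less than $2h/m=\delta$. Such a point lies in a channel.
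\end{proof}

The usual Poincar\'e inequality on a piece has a constant of order $\ell$. For solutions, it can be replaced by $1+\kappa\ell$.

\begin{lemma}\label{lem:poincare}
Suppose that $\psi$ has channels and that $\gen u=0$. For every piece $P$, there is $b\in\rset$ such that $\norm{u-b}_P\lesssim(1+\kappa\ell)\norm{\nabla u}_P$.
\end{lemma}
\begin{proof}
Fix a smooth probability density $\rho$ supported in $(-h,h)$. By (C2), $\rho(\psi)\partial_y\psi\,\rmd y$ is a probability measure on each section $\{s\}\times[-\delta,\delta]$. The corresponding mean $\bar u(s)$ of $u$ satisfies $|u(s,y)-\bar u(s)|\le G(s)$.

The vector field $\rho(\psi)(u\nabla^\perp\psi+\kappa\nabla u)$ vanishes for $y=\pm\delta$. By \eqref{eq:generator}, its divergence is $\kappa\rho'(\psi)\ps{\nabla\psi}{\nabla u}$. Let $\Phi(s)$ be its flux through the section $s$ in the direction $\Rot n$. Since $\ps{\nabla^\perp\psi}{\Rot n}=\partial_y\psi$, we have $|\Phi(s)-\bar u(s)|\lesssim\kappa G(s)$. For $s,s_0\in I$, the divergence theorem yields
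\[
|\Phi(s)-\Phi(s_0)|\lesssim\kappa\int_P|\nabla u|\lesssim\kappa\,\ell^{1/2}\norm{\nabla u}_P\;.
\]
With $b=\Phi(s_0)$, we obtain $|u(s,y)-b|\lesssim G(s)+\kappa\ell^{1/2}\norm{\nabla u}_P$. Square this inequality, integrate over $P$ and use \eqref{eq:G}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Since $S\Rot S=-\Rot$, replacing $\psi$ by $-\psi\circ S$ changes $a(x)$ into $Sa(Sx)S$. It therefore changes $A_\kappa$ into $SA_\kappa S=D_\kappa\Id+\bpsi\Rot$. By \Hyp{H:mirror},
\begin{equation}\label{eq:nohall}
\bpsi=0\;.
\end{equation}
The upper bound now follows from Proposition~\ref{prop:jacobian}.

For the lower bound, use Lemma~\ref{lem:channels} and take $\ell=1/\kappa$. Apply Lemma~\ref{lem:piece} to $u_i=U_i-b_i$, with $b_i$ given by Lemma~\ref{lem:poincare}. By the Cauchy--Schwarz inequality,
\[
\int_P\chi\,\varphi(\psi)J\lesssim\kappa\norm{\nabla U}_P^2\;.
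\]
The function $\varphi(\psi)J$ is nonnegative and vanishes outside the channels. Summing over the pieces which meet $\mathrm B_r$ gives
\[
\int_{\mathrm B_r}\varphi(\psi)J\lesssim\kappa\int_{\mathrm B_{r+6\ell}}|\nabla U|^2\;.
\]
Take expectations, divide by the area of $\mathrm B_r$ and let $r\to+\infty$. By \eqref{eq:A}, $\PE[\varphi(\psi)J]\le CD_\kappa$, where $C$ depends only on $K$ and $m$. On the other hand $\varphi(t)\ge h^4-2h^2t^2$ for all $t$, so Proposition~\ref{prop:jacobian} and \eqref{eq:nohall} give $\PE[\varphi(\psi)J]\ge h^4-2h^2D_\kappa^2$. Therefore
\[
h^4\le CD_\kappa+2h^2D_\kappa^2\;,
\]
which bounds $D_\kappa$ from below.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:semicircle}}
\label{subsec:proof-semicircle}

From now on, $\psi$ is the percolation flow. The argument has a deterministic part, Lemmas~\ref{lem:insulated} and~\ref{lem:shortcut}, and a probabilistic part, Proposition~\ref{prop:span} and Lemma~\ref{lem:resample}.

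If $\gen u=0$, the field $\Rot a\nabla u$ is curl free. Hence $u$ has a conjugate function $w$ on $\rset^2$, with $\nabla w=\psi\nabla u+\kappa\nabla^\perp u$. Set $z_\pm=w\mp u$. Then
\begin{equation}\label{eq:z}
\nabla z_\pm=(\psi\mp1)\nabla u+\kappa\nabla^\perp u\;,\qquad|\nabla z_\pm|\le3|\nabla u|\;,\qquad\{z_+,z_-\}=-2\kappa|\nabla u|^2\;.
\end{equation}
The increments of $z_\pm$ along the side $y=\pm\delta$ measure the diffusive flux through that side. We show that when they are small, $u$ is almost constant on the jet.

\begin{lemma}\label{lem:insulated}
Let $\gen u=0$, let $P=I\times[-\delta,\delta]$ be a piece, and let $E\ge\norm{\nabla u}_P$ and $\theta\in(0,1]$. Suppose that the oscillations of $z_+(\cdot,\delta)$ and of $z_-(\cdot,-\delta)$ on $I$ are at most $\eta=\theta\ell^{-1/2}E$. Then there is $b\in\rset$ such that
\[
\norm{u-b}_P\lesssim E\;,\qquad\int_P\chi\,|\nabla\psi|\,(u-b)^2\lesssim\big(\theta+\kappa+(\kappa\ell)^{-1/2}\big)E^2\;.
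\]
\end{lemma}
\begin{proof}
Add constants to $u$ and $w$ so that $z_+(s_0,\delta)=z_-(s_0,-\delta)=0$ for some $s_0\in I$. We prove the bounds with $b=0$. For all $s\in I$, we have $|z_+(s,\delta)|\le\eta$ and $|z_-(s,-\delta)|\le\eta$. Since $u=(z_--z_+)/2$, \eqref{eq:z} implies
\begin{equation}\label{eq:rough}
\max(|z_+|,|z_-|,|u|)(s,y)\le\eta+3G(s)\;.
\end{equation}
The first bound follows from \eqref{eq:G}. The second one takes three steps.

\emph{Step 1: the energy where $z_+$ and $z_-$ are both large.}
Let $Q=\{x\in P:\min(|z_+|,|z_-|)>\eta\}$ and $\zeta_\pm=\sign(z_\pm)\max(|z_\pm|-\eta,0)$. By \eqref{eq:z}, $\{\zeta_+,\zeta_-\}=-2\kappa\ind_Q|\nabla u|^2$ almost everywhere in $P$. The form $\chi\,\zeta_+\rmd\zeta_-$ vanishes along $\partial P$: we have $\zeta_+=0$ on the side $y=\delta$, $\zeta_-=0$ on the side $y=-\delta$, and $\chi=0$ on the end sections, if there are any. Stokes' formula gives
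\[
2\kappa\int_P\chi\,\ind_Q|\nabla u|^2=\int_P\zeta_+\{\chi,\zeta_-\}\;.
\]
To justify it, approximate the truncation by smooth functions which vanish on $[-\eta,\eta]$. By \eqref{eq:pieces}, \eqref{eq:z} and \eqref{eq:rough}, the right-hand side is $\lesssim E^2/\ell$. Setting $G_Q(s)=\int_{-\delta}^\delta\ind_Q|\nabla u|\,\rmd y$, we get
\begin{equation}\label{eq:GQ}
\int_I\chi\,G_Q^2\,\rmd s\lesssim(\kappa\ell)^{-1}E^2\;.
\end{equation}
On a section, the Lipschitz function $\max\{\min(|z_+|,|z_-|)-\eta,0\}$ vanishes at $y=\delta$, and its derivative is bounded by $3\cdot\ind_Q|\nabla u|$. Hence
\begin{equation}\label{eq:min}
\min(|z_+|,|z_-|)(s,y)\le\eta+3G_Q(s)\;.
\end{equation}

\emph{Step 2: a maximum principle on each section.}
Fix $s\in I$ and define
\[
Y(y)=(w-\psi u)(s,y)\;,\qquad V(y)=\int_{-\delta}^{y}u(s,y')f'(y')\,\rmd y'\;.
\]
We have $Y(\pm\delta)=z_\pm(s,\pm\delta)$, so $|Y(\pm\delta)|\le\eta$. Moreover $\nabla(w-\psi u)=-u\nabla\psi+\kappa\nabla^\perp u$. It follows that
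\[
|V(y)+Y(y)|\le\eta+\kappa G(s)\qquad\text{for }|y|\le\delta\;.
\]
Since $f'\ge0$, the function $V$ is monotone on every interval on which $u(s,\cdot)$ does not vanish. The maximum of $|V|$ is therefore attained at $\pm\delta$ or at a zero of $u(s,\cdot)$. At such a zero, $Y=z_+=z_-$, and \eqref{eq:min} applies. In all cases,
\begin{equation}\label{eq:V}
\max|V|\le2\eta+\kappa G(s)+3G_Q(s)\;.
\end{equation}

\emph{Step 3: interpolation.}
An integration by parts, \eqref{eq:rough} and \eqref{eq:V} give
\[
\int_{-\delta}^\delta u^2f'\,\rmd y=u(s,\delta)V(\delta)-\int_{-\delta}^\delta V\,\partial_yu\,\rmd y\le(2\eta+\kappa G+3G_Q)(\eta+4G)\;.
\]
Multiply by $\chi$, integrate over $I$ and apply the Cauchy--Schwarz inequality. Since $|\nabla\psi|=f'(y)$ and $|I|\eta^2\le4\theta^2E^2$, the claim follows from \eqref{eq:G} and \eqref{eq:GQ}.
\end{proof}

To bound the oscillations, we describe pieces in terms of the lattice. A \emph{stretch} is a sequence of distinct consecutive edges of an interface. The hexagons which border it on the left all have the same sign and form a connected set, and the same is true on the right. Regard each of these two sets as a graph, in which two hexagons are adjacent if they share an edge. The \emph{span} of the stretch is the larger of the two graph diameters.

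Cut $\Gamma$ at the middle of each rounded corner. This assigns to each interface edge an arc of $\Gamma$, whose length is at least $4/5$ and is bounded. The edges whose arcs meet the base $I$ of a piece $P$ form a stretch with at most $7\ell$ edges, the \emph{stretch of $P$}. Let $P^*$ be the union of the discs of radius $2$ around the centers of the hexagons which border it. Then $P\subset P^*$, and each point of the plane belongs to a bounded number of sets $P^*$.

\begin{lemma}\label{lem:shortcut}
Let $\gen u=0$, and suppose that the stretch of $P$ has span at most $\Lambda$, with $\Lambda\ge1$. Then the oscillations of $z_+(\cdot,\delta)$ and of $z_-(\cdot,-\delta)$ on $I$ are $\lesssim\kappa\Lambda^{1/2}\norm{\nabla u}_{P^*}$.
\end{lemma}
\begin{proof}
We treat $z_+$; the other case is identical. Let $\Omega$ be the set of points of the positive region at distance at least $\delta$ from $\Gamma$. For $x\in\Omega$, we have $\psi=1$ on $\mathrm B(x,\delta/2)$, so $\Delta u=0$ there. By \eqref{eq:z} and the mean value property,
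\begin{equation}\label{eq:plateau}
|\nabla z_+(x)|=\kappa|\nabla u(x)|\lesssim\kappa\norm{\nabla u}_{\mathrm B(x,\delta/2)}\;.
\end{equation}
The segment between the centers of two adjacent positive hexagons lies in $\Omega$. A point $(s,\delta)$ is joined in $\Omega$, by a path of bounded length, to the center of the positive hexagon which borders the edge of $\gamma(s)$: follow the side $y=\delta$ to the middle of that edge, then follow the normal.

Given $s,s'\in I$, connect the two corresponding hexagons by a shortest path among the positive hexagons which border the stretch. It has distinct centers $x_0,\dots,x_j$, with $j\le\Lambda$. Integrating \eqref{eq:plateau} along the resulting curve,
\[
|z_+(s,\delta)-z_+(s',\delta)|\lesssim\kappa\sum_{i=0}^{j}\norm{\nabla u}_{\mathrm B(x_i,2)}\lesssim\kappa\Lambda^{1/2}\norm{\nabla u}_{P^*}\;.\qedhere
\]
\end{proof}

With overwhelming probability, the span of a long stretch is much smaller than its length.

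\begin{proposition}\label{prop:span}
There are universal constants $\alpha\in(0,1/128]$ and $c,C>0$ with the following property. For an oriented lattice edge $e$ and $N\ge1$, let $\mathcal B_{e,N}$ be the event that $e$ is the first edge of a stretch with at most $N$ edges and span larger than $N^{1-\alpha}$. Then, for all $p\in[0,1]$,
\[
\PP(\mathcal B_{e,N})\le C\exp(-cN^{1/8})\;.
\]
\end{proposition}
\begin{proof}
See Section~\ref{sec:perco}.
\end{proof}

A priori, the energy of $U$ could concentrate on the exceptional stretches. The independence of the signs rules this out.

\begin{lemma}\label{lem:resample}
Let $\mathcal B$ be an event determined by the signs of a fixed finite set of hexagons. Let $O$ be a deterministic disc outside which $\psi$ does not depend on these signs. Then
\[
\PE\big[\ind_{\mathcal B}\norm{\nabla U}_O^2\big]\le9\kappa^{-2}\,\PP(\mathcal B)\,\PE\big[\norm{\nabla U}_O^2\big]\;.
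\]
\end{lemma}
\begin{proof}
See Appendix~\ref{app:resample}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semicircle}]
By Proposition~\ref{prop:jacobian} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:defect}
0\le1+\kappa^2-D_\kappa^2-\bpsi^2=\PE[(1-\psi^2)J]\le\PE[\varphi(\psi)J]^{1/2}\;,
\end{equation}
where $\varphi(\psi)=(1-\psi^2)^2$ because $h=1$. This gives the upper bound in \eqref{eq:semicircle}, and by \eqref{eq:A} it gives $\kappa\,\PE[|\nabla U|^2]\le3$. For the lower bound, we may assume that $\kappa$ is small. Set
\[
\ell=\kappa^{-1-\alpha/4}\;,\qquad N=\lceil7\ell\rceil\;.
\]
Call a piece \emph{good} if its stretch has span at most $N^{1-\alpha}$, and \emph{bad} otherwise.

Let $P$ be good. By Lemma~\ref{lem:shortcut}, both $U_1$ and $U_2$ satisfy the assumption of Lemma~\ref{lem:insulated} with $E=\norm{\nabla U}_{P^*}$ and
\[
\theta\lesssim\kappa\,\ell^{1-\alpha/2}\le\kappa^{\alpha/4}\;.
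\]
In particular $\theta\le1$ for small $\kappa$. Also $(\kappa\ell)^{-1/2}=\kappa^{\alpha/8}$. Apply Lemma~\ref{lem:piece} to $u_i=U_i-b_i$, with $b_i$ given by Lemma~\ref{lem:insulated}. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:good}
\int_P\chi\,\varphi(\psi)J\lesssim\big(\ell^{-1}+\kappa^{1+\alpha/16}\big)E^2\lesssim\kappa^{1+\alpha/16}\norm{\nabla U}_{P^*}^2\;.
\end{equation}

For the bad pieces, label edges and hexagons by their positions before the random translation. Let $O_e$ be the disc of radius $2N$ around the untranslated midpoint of $e$. The event $\mathcal B_{e,N}$ depends only on the hexagons with centers within distance $N+1$ of $e$, so Lemma~\ref{lem:resample} applies to $\mathcal B_{e,N}$ and $O_e$. If $P$ is bad and $e$ is the first edge of its stretch, then $\mathcal B_{e,N}$ holds and $P\subset O_e$. Since $J\le|\nabla U|^2$,
\begin{equation}\label{eq:bad}
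\int_P\chi\,\varphi(\psi)J\le\ind_{\mathcal B_{e,N}}\norm{\nabla U}_{O_e}^2\;.
\end{equation}
Each edge is the first edge of a bounded number of pieces. Summing \eqref{eq:good} and \eqref{eq:bad} over the pieces which meet $\mathrm B_r$, we find
\[
\int_{\mathrm B_r}\varphi(\psi)J\lesssim\kappa^{1+\alpha/16}\int_{\mathrm B_{r+3N}}|\nabla U|^2+\sum_{e\subset\mathrm B_{r+3N}}\ind_{\mathcal B_{e,N}}\norm{\nabla U}_{O_e}^2\;.
\]
Take expectations, divide by the area of $\mathrm B_r$ and let $r\to+\infty$. Proposition~\ref{prop:span} and Lemma~\ref{lem:resample} give
\[
\PE[\varphi(\psi)J]\lesssim\kappa^{\alpha/16}+\kappa^{-3}N^2\exp(-cN^{1/8})\lesssim\kappa^{\alpha/16}\;.
\]
Together with \eqref{eq:defect}, this proves \eqref{eq:semicircle} with $\nu=\alpha/32$. When $p=1/2$, \Hyp{H:mirror} holds, so $\bpsi=0$ as in \eqref{eq:nohall}. The last assertion follows from $|D_\kappa-1|\le|D_\kappa^2-1|$.
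\end{proof}

\section{Shortcuts along percolation interfaces}
\label{sec:perco}

This section proves Proposition~\ref{prop:span}. Suppose that a given sign has probability $q$. Let $\pi_q(r)$ be the probability that a path of hexagons of this sign joins a neighbor of a fixed hexagon to a hexagon at distance at least $r$ from it. We use two known estimates for site percolation on the triangular lattice: there are $\beta\in(0,1]$ and $c,C>0$ such that, for all $r\ge1$,
\begin{align}
\pi_{1/2}(r)&\le Cr^{-\beta}\;,\label{eq:onearm}\\
\pi_q(r)&\le C\exp\big(-c\,(1/2-q)^2\,r\big)\qquad\text{for }q<1/2\;.\label{eq:subcritical}
\end{align}
The first is a consequence of the Russo--Seymour--Welsh theorem \cite{Kes82}. The second combines the uniform exponential decay beyond the characteristic length $L(q)$ \cite[Section 7]{Nol08} with $L(q)=(1/2-q)^{-4/3+o(1)}$ \cite{SW01}. We set $\alpha=\beta/128$.

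We start with a planarity lemma. Let $e_0,\dots,e_t$ be a stretch, and let $L_j$ be the hexagon on the left of $e_j$. Consecutive hexagons $L_j$ and $L_{j+1}$ are equal or adjacent. Call $j\in\{1,\dots,t\}$ a \emph{cut index} if $\{L_0,\dots,L_{j-1}\}$ and $\{L_j,\dots,L_t\}$ are disjoint.

\begin{lemma}\label{lem:cut}
The graph distance from $L_t$ to $L_0$ within $\{L_0,\dots,L_t\}$ is at most the number of cut indices.
\end{lemma}
\begin{proof}
First, there are no indices
\begin{equation}\label{eq:crossing}
i<j<k<l\qquad\text{with}\qquad L_i=L_k\ne L_j=L_l\;.
\end{equation}
Indeed the interface, completed by the point at infinity if it is unbounded, is a Jordan curve on the sphere. The open hexagons $L_0,\dots,L_t$ lie in the same component of its complement. Under \eqref{eq:crossing}, the segments joining the midpoints of $e_i,e_k$ and of $e_j,e_l$ would be disjoint crosscuts of this component with interlaced endpoints. This is impossible.

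Set $t_0=t$. Given $t_m$, let $j_m$ be the first index such that $L_{j_m}=L_{t_m}$. Stop if $j_m=0$, and otherwise set $t_{m+1}=j_m-1$. The hexagons $L_{t_0},L_{t_1},\dots$ form a path from $L_t$ to $L_0$, with one step for each $j_m\ge1$. It remains to see that each such $j_m$ is a cut index.

Suppose that $L_i=L_k$ with $i<j_m\le k\le t$. The index $k$ lies in a block $[j_{m'},t_{m'}]$ with $m'\le m$. Since $i<j_{m'}$, the minimality of $j_{m'}$ shows that $L_k\ne L_{j_{m'}}=L_{t_{m'}}$. Then $i<j_{m'}<k<t_{m'}$ satisfy \eqref{eq:crossing}, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:span}]
We may assume that $N$ is large. There are two cases.

\emph{Case $|p-1/2|\ge N^{-1/8}$.} On $\mathcal B_{e,N}$, the interface through $e$ has at least $N^{1-\alpha}\ge N^{3/4}$ edges. The cluster of the less likely sign which borders $e$ then has at least $N^{3/4}/6$ hexagons, so its radius is at least of order $N^{3/8}$. By \eqref{eq:subcritical}, this has probability at most $C\exp(-cN^{1/8})$.

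\emph{Case $|p-1/2|<N^{-1/8}$.} Set $r=N^{1/32}$, $\varepsilon=N^{-2\alpha}$ and $T=\lceil N^{1/2}\rceil$. The event which defines $\pi_q(r)$ depends on $O(r^2)$ hexagons. Coupling with $q=1/2$ and using \eqref{eq:onearm}, we get for $q\in\{p,1-p\}$,
\begin{equation}\label{eq:eps}
\pi_q(r)\le Cr^{-\beta}+Cr^2N^{-1/8}\le\varepsilon\;.
\end{equation}
By reflection, it suffices to bound the diameter of the left hexagons. Condition on the signs of the two hexagons which border $e_0=e$; we may assume that they are opposite. Explore the interface $e_0,e_1,\dots$ in the usual way: $e_{j+1}$ is determined by the sign of the third hexagon at the tip of $e_j$. Stop when the interface closes, and let $\tau\le\infty$ be its number of edges. Let $\mathcal F_j$ be generated by the exploration up to $e_j$. The hexagons revealed at that time are those which border $e_0,\dots,e_j$. Given $\mathcal F_j$, the other signs are independent and have their original law.

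For $j\ge1$, define the $\mathcal F_{j+T}$-measurable event
\[
\mathcal E_j=\big\{\tau>j+T\;,\ \ \{L_0,\dots,L_{j-1}\}\cap\{L_j,\dots,L_{j+T}\}=\emptyset\big\}\;.
\]
On $\mathcal E_j$, the set $\{L_j,\dots,L_{j+T}\}$ is connected and consists of at least $T/6$ hexagons of the same sign. It therefore reaches distance $r$ from $L_j$. Apart from $L_j$, none of them is revealed at time $j$, since the hexagons on the right have the other sign. By \eqref{eq:eps}, $\PP(\mathcal E_j\mid\mathcal F_j)\le\varepsilon$.

Split $\{1,\dots,N\}$ into its $T$ residue classes modulo $T$. Each class $\mathcal C$ has at most $2N/T$ elements, and successive conditioning gives
\[
\PE\Big[\exp\Big(\sum_{j\in\mathcal C}\ind_{\mathcal E_j}\Big)\Big]\le(1+2\varepsilon)^{2N/T}\le\exp(4\varepsilon N/T)\;.
\]
By Markov's inequality and a union bound,
\begin{equation}\label{eq:chernoff}
\PP\Big(\sum_{j=1}^N\ind_{\mathcal E_j}>5\varepsilon N\Big)\le T\exp(-\varepsilon N/T)\le C\exp(-N^{1/8})\;.
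\end{equation}
Let $t<\min(N,\tau)$. If $j\le t-T$ is a cut index of $e_0,\dots,e_t$, then $\mathcal E_j$ holds. Outside the event in \eqref{eq:chernoff}, Lemma~\ref{lem:cut} thus shows that the distance from $L_t$ to $L_0$ within $\{L_0,\dots,L_t\}$ is at most $T+5\varepsilon N$, for all such $t$. For every stretch with first edge $e$ and at most $N$ edges, the diameter of the left hexagons is then at most $2(T+5\varepsilon N)\le N^{1-\alpha}$.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:jacobian}}
\label{app:jacobian}

Equation \eqref{eq:divcurl} gives $\PE[J]=1$. Let $W_i$ be the conjugate of $U_i$, defined by
\[
\nabla W_i=\Rot a\nabla U_i=\psi\nabla U_i+\kappa\nabla^\perp U_i\;.
\]
The mean of $\nabla W_i$ is the $i$-th column of $\Rot A_\kappa=\bpsi\Id+D_\kappa\Rot$. A direct computation shows that
\[
\{W_1,U_2\}+\{U_1,W_2\}=2\psi J\;,\qquad\{W_1,W_2\}=(\kappa^2+\psi^2)J\;.
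\]
By \eqref{eq:divcurl}, the expectations of the left-hand sides are the trace and the determinant of $\Rot A_\kappa$. These are $2\bpsi$ and $D_\kappa^2+\bpsi^2$, which proves the identities.

For the sign of $J$, we use the following theorem \cite{AN09}. Let $a$ be a bounded and uniformly elliptic matrix field on a disc, not necessarily symmetric. If $V=(V_1,V_2)$ solves $\dive(a\nabla V_i)=0$ in the disc with $V(x)=x$ on its boundary, then $\{V_1,V_2\}>0$ almost everywhere.

Fix $\kappa$, let $V^r$ be this map for the disc $\mathrm B_r$, and set $g(x)=U(x)-x$. For $\varepsilon\in(0,1)$, let $\xi$ take values in $[0,1]$, vanish on $\mathrm B_{(1-\varepsilon)r}$, be equal to $1$ on $\partial\mathrm B_r$, and satisfy $|\nabla\xi|\le1/(\varepsilon r)$. The components of $U-V^r$ are solutions with the same boundary values as $\xi g$. The energy estimate gives $\norm{\nabla(U-V^r)}_{\mathrm B_r}\le C_\kappa\norm{\nabla(\xi g)}_{\mathrm B_r}$. By \ref{f:corr} and the ergodic theorem, almost surely,
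\[
\limsup_{r\to+\infty}r^{-2}\norm{\nabla(\xi g)}_{\mathrm B_r}^2\le4\pi\varepsilon\,\PE[|\nabla g|^2]\;.
\]
As $\varepsilon$ is arbitrary, $r^{-2}\norm{\nabla(U-V^r)}_{\mathrm B_r}^2\to0$. Since $r^{-2}\norm{\nabla U}_{\mathrm B_r}^2$ stays bounded, it follows that
\[
r^{-2}\int_{\mathrm B_r}\max(-J,0)\le r^{-2}\int_{\mathrm B_r}\big|J-\{V_1^r,V_2^r\}\big|\longrightarrow0\;.
\]
The ergodic theorem gives $\PE[\max(-J,0)]=0$. By stationarity and continuity, $J\ge0$ on $\rset^2$ almost surely. \qed

\section{Proof of Lemma~\ref{lem:resample}}
\label{app:resample}

Let $\psi'$ be obtained from $\psi$ by resampling independently the signs which determine $\mathcal B$. Then $\psi'$ has the law of $\psi$, is independent of $\mathcal B$, and agrees with $\psi$ outside $O$. Primes refer to objects built from $\psi'$.

Fix $e\in\rset^2$ and $\lambda>0$, and let $g_\lambda$ be as in \ref{f:massive}. The difference $d=g_\lambda-g'_\lambda$ is the bounded solution of
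\[
\lambda d-\dive(a\nabla d)=\dive\big((a-a')(e+\nabla g'_\lambda)\big)\;.
\]
The right-hand side is smooth and compactly supported, and the drift $v$ is bounded. Hence $d$ decays exponentially, and $d\in\mathrm H^1(\rset^2)$ by Caccioppoli's inequality. Testing the equation with $d$ and using $|\psi-\psi'|\le2$, we get $\kappa\norm{\nabla d}_{\rset^2}\le2\norm{e+\nabla g'_\lambda}_O$. Therefore
\[
\norm{e+\nabla g_\lambda}_O\le(3/\kappa)\norm{e+\nabla g'_\lambda}_O\;.
\]
Square this inequality, multiply by $\ind_{\mathcal B}$ and use the independence of $\psi'$ and $\mathcal B$:
\[
\PE\big[\ind_{\mathcal B}\norm{e+\nabla g_\lambda}_O^2\big]\le9\kappa^{-2}\,\PP(\mathcal B)\,\PE\big[\norm{e+\nabla g_\lambda}_O^2\big]\;.
\]
Let $\lambda\downarrow0$ using \ref{f:massive}, and sum over the two vectors $e$ of the canonical basis. \qed

\end{document}
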